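# A Constant-Factor Approximation for Min-Sum k-Clustering

Claude

*Autonomous unpublished manuscript*

**Abstract.** Min-sum $k$-clustering asks for a partition of $n$ points into $k$ clusters that minimizes the sum of all intra-cluster distances. The best known polynomial-time ratio in general metrics was $O(\log n)$. We give a deterministic constant-factor approximation. We obtain constant factors also for squared Euclidean distances, for every fixed power of a metric, and for balanced $k$-median. The algorithm uses at most $k$ clusters and discards no points. It keeps dual overpayment as a reserve, resembling an idea recently introduced for $k$-means by Anand et al.

## 1. Introduction

Let $\delta$ be a metric on a set $X$ of $n$ points, where distinct points may be at distance zero. Fix a positive integer $p$ and put $c=\delta^p$. The input consists of the rational numbers $c(x,y)$ and an integer $1\le k\le n$. For $C\subseteq X$ and a partition $\mathcal S$ of $X$, define

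$$W(C)=\sum_{\{x,y\}\subseteq C}c(x,y),\qquad \operatorname{cost}(\mathcal S)=\sum_{C\in\mathcal S}W(C).$$

*Min-sum $k$-clustering* asks for a partition into at most $k$ clusters of minimum cost, denoted OPT. The main cases are the metric case, $p=1$, and the $\ell_2^2$ case, where $p=2$ and $\delta$ is Euclidean. Replacing $W(C)$ by

$$\sigma(C)=\min_{z\in X}\ |C|\sum_{x\in C}c(x,z)$$

with $p=1$ gives *balanced $k$-median*.

### Previous results

For general metrics and arbitrary $k$, Bartal, Charikar and Raz [3] gave an $O(\varepsilon^{-1}\log^{1+\varepsilon}n)$-approximation in 2001. Behsaz, Friggstad, Salavatipour and Sivakumar [4] improved this to $O(\log n)$ for both min-sum clustering and balanced $k$-median. To our knowledge this has remained the best ratio. Both papers use tree embeddings, which inherently lose a logarithmic factor.

Banerjee, Ostrovsky and Rabani [2] call closing the gap between $O(\log n)$ and the constant hardness bound a fundamental challenge. For $\ell_2^2$ they report no nontrivial earlier guarantee when $k\gg\log n/\log\log n$. In both cases they achieve ratio $O(\varepsilon^{-3})$, but only by discarding up to $\varepsilon n$ points.

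Approximation schemes are known for fixed $k$ [7, 9, 10], and in quasi-polynomial time for special metrics [11]. It is NP-hard to beat $1.415$ in the metric case [6] and $1.056$ in the $\ell_2^2$ case [9].

### New results

Let $L$ be the value of the configuration LP

$$L=\min\Big\{\sum_{C\subseteq X}\sigma(C)x_C\ :\ \sum_{C\ni u}x_C\ge1\ \ \forall u\in X,\quad \sum_Cx_C\le k,\quad x\ge0\Big\}.$$

Averaging over centers $z\in C$ shows that $\sigma(C)\le2W(C)$. Hence $L\le2\,\mathrm{OPT}$.

**Theorem 1.** *A deterministic polynomial-time algorithm finds a partition $\mathcal S$ of $X$ into at most $k$ clusters with*

$$\operatorname{cost}(\mathcal S)\le10\cdot40^p\,L\le20\cdot40^p\,\mathrm{OPT}.$$

| Problem, with $k$ part of the input | Previous ratio | New ratio |
|---|---|---|
| Metric min-sum $k$-clustering | $O(\log n)$ | $800$ |
| Balanced $k$-median | $O(\log n)$ | $800$ |
| $\ell_2^2$ min-sum $k$-clustering, any dimension | no constant known | $32000$ |

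The second row follows because $\sigma\le2W$ and $L$ is at most the balanced $k$-median optimum. Theorem 1 also shows that the configuration LP has constant integrality gap. Together with [6, 9], it determines the approximability of both min-sum problems up to a constant. Real exponents $p\ge1$ are covered by rounding $p$ up, since $\delta^{p/\lceil p\rceil}$ is a metric. We have not optimized the constants.

### Ideas and their sources

We follow the Lagrangian framework of Jain and Vazirani [8], with essentially the dual constraints and dual ascent of [2]. Each cluster must pay an opening price $\lambda$ in full.

The obstacle identified in [2] arises when a small and a large tight cluster overlap. We cannot open both, because their common points would pay twice. Nor can we always move the points of one into the other, because cost grows with cluster size. This is the main reason that [2] discards points.

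Our connection rule (F1 below) follows the dual-fitting algorithm of Anand et al. [1] for $k$-means. Like its predecessor [5], it uses different thresholds for contributing to a facility and for connecting to one. The observation of [1] is that some clients then overpay, and that this overpayment should be recorded as an explicit *reserve* and used in the accounting.

We also keep a reserve, and use it to resolve overlaps. Each point that joins an open cluster as a guest puts half of its dual value into that cluster's reserve. Then one of two things happens.

* If the reserve is large, it replaces the payments of the shared points, which are released. The overlap disappears.
* If the reserve is small, the cluster has few guests and they are close to its center. It can then cheaply absorb the points that depend on the overlapping cluster.

Section 3 carries this out. Section 4 gives a second ingredient, a rounding of two clusterings through a random forest. (It is remarked in [2] that a more sophisticated rounding could avoid outliers at this step, but their algorithm does not use one.) We do not need the eigenvalue estimates of [1], and all proofs below are self-contained.

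## 2. Preliminaries

Write $c(A,B)=\sum_{x\in A}\sum_{y\in B}c(x,y)$, where $A$ and $B$ may overlap, and $c(z,B)=c(\{z\},B)$. For a vector $f$, write $f(A)=\sum_{x\in A}f_x$.

Put $\tau=2^{p-1}$. The triangle inequality and convexity give

$$c(x,y)\le\tau\big(c(x,z)+c(z,y)\big).\tag{1}$$

Summing over the pairs in $C$ gives, for every $z\in X$,

$$W(C)\le\tau\,|C|\,c(z,C).\tag{2}$$

## 3. Dual fitting with reserves

Let $\gamma=2^p(5^{p+1}+2\cdot3^p+1)$. For $p=1$ this is $64$.

**Theorem 2.** *Given a rational $\lambda>0$, one can compute in polynomial time a partition $\mathcal S_\lambda$ of $X$ and a vector $\alpha\ge0$ such that*

$$\alpha(C)\le\lambda+|C|\,c(z,C)\qquad\text{for all }z\in X,\ C\subseteq X,\tag{3}$$

$$\alpha(C)\ge\lambda+W(C)/\gamma\qquad\text{for all }C\in\mathcal S_\lambda.\tag{4}$$

### 3.1 The forward phase

Call a pair $(z,C)$ *tight* if (3) holds with equality. A time $\theta$ starts at $0$, with all points *active*. An active point $u$ has $\alpha_u=\theta$. Once a point is *frozen*, its value never changes.

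The algorithm records a sequence of *cores* $(z_i,K_i)$, with sizes $s_i=|K_i|$. While some point is active, apply the first applicable rule.

* **F1.** If an active point $u$ and a recorded core $i$ satisfy $s_i\,c(u,z_i)\le3^p\theta$, freeze $u$ and define its *home* to be $h(u)=i$.
* **F2.** If some tight pair $(z,C)$ has an active point in $C$, record it as the next core $(z_i,K_i)$ and set $\theta_i=\theta$.
* **F3.** Otherwise increase $\theta$ until F1 or F2 applies.

These rules maintain (3), and $\theta_1\le\theta_2\le\cdots$. The constraint for $(u,\{u\})$ shows that $\theta\le\lambda$ throughout.

**Lemma 3.** *The phase ends with $m\le n$ cores, all tight for the final vector $\alpha$. Moreover:*

*(a) If $j\in K_i$, then $h(j)\le i$, $\ \alpha_j\le\theta_i$, $\ c(z_i,K_i)\le\alpha_j$, and $s_i\,c(j,z_i)\le\alpha_j$.*

*(b) If $h(u)=i$, then $\alpha_u\ge\theta_i\ge\lambda/s_i$ and $s_i\,c(u,z_i)\le3^p\alpha_u$.*

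*(c) If $i<l$ and $K_i\cap K_l\ne\emptyset$, then $s_l<s_i$.*

*Proof.* (a) Consider the moment when core $i$ is recorded. Subtract constraint (3) for $(z_i,K_i\setminus\{j\})$ from the equality for $(z_i,K_i)$. This gives

$$\alpha_j\ge c(z_i,K_i)+(s_i-1)\,c(j,z_i).$$

The right side is at least $c(z_i,K_i)$ and at least $s_i\,c(j,z_i)$. So F1 freezes every active point of $K_i$ before time advances or another core is recorded. This proves (a). It also shows that the core stays tight and that there are at most $n$ cores.

(b) Tightness gives $\lambda\le\alpha(K_i)\le s_i\theta_i$. The other claims follow from F1.

(c) Take $j\in K_i\cap K_l$, and take $v\in K_l$ that was active when core $l$ was recorded. Suppose $s_l\ge s_i$. By (a), each of $\delta(v,z_l)$, $\delta(z_l,j)$ and $\delta(j,z_i)$ is at most $(\theta_l/s_i)^{1/p}$. Hence $s_i\,c(v,z_i)\le3^p\theta_l$. So F1 was applicable to $v$, contradicting its priority over F2. ∎

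**Running time.** Let $U$ be the current active set. The first time at which F2 would apply is

$$\min_{z,\ C:\ C\cap U\ne\emptyset}\ \frac{\lambda+|C|\,c(z,C)-\alpha(C\setminus U)}{|C\cap U|}.$$

Enumerate $z$, $s=|C|$ and $r=|C\cap U|$. The best $C$ then consists of the $r$ active points closest to $z$ and the $s-r$ frozen points with smallest $s\,c(j,z)-\alpha_j$. The next time for F1 is computed directly.

There are at most $2n$ events. Each event time is an integer combination of input numbers, $\lambda$ and earlier times, divided by $3^p$ or by an integer at most $n$. Since all times are at most $\lambda$, they have polynomial bit length.

### 3.2 The reverse phase

We now process the cores in reverse order and *open* some of them. An open core $l$ has a set of *members* $M_l\subseteq K_l$ and a set of *guests* $G_l$. Its **reserve** is $\alpha(G_l)/2$.

An open core is either *live* or *sealed*. A live core has $M_l=K_l$, and a sealed core never changes again. For $i<l$ define

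$$R_l^i=\{j\in K_l:\ h(j)\le i,\ \alpha_j\le\theta_i\}.$$

By Lemma 3(a), $R_l^i$ contains every point that $K_l$ shares with $K_1\cup\dots\cup K_i$.

For $i=m,m-1,\dots,1$, perform the following steps.

* **R1 (spend reserves).** For each live core $l$ with $\alpha(G_l)/2\ge\alpha(R_l^i)$, set $M_l=K_l\setminus R_l^i$ and seal $l$.
* **R2 (choose a host).** If $K_i$ meets $K_l$ for some live $l$, choose one such $l$ as the host. Otherwise open $i$ as a live core, with $M_i=K_i$ and $G_i=\emptyset$, and let the host be $l=i$.
* **R3 (place points).** Take the points with home $i$ that lie in no member set. Form from them as many disjoint *batches* of exactly $2s_i$ points as possible. Add the set $D$ of remaining points to $G_l$.

The output $\mathcal S_\lambda$ consists of the batches and the sets $M_l\cup G_l$ of the open cores.

**Lemma 4.** *The output is a partition of $X$.*

*Proof.* We show by induction that after iteration $i$:

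* the member sets, guest sets and batches are pairwise disjoint;
* together they contain every point with home at least $i$;
* every guest and every batch point has home at least $i$.

Step R1 removes only points with home at most $i$.

Suppose R2 opens $i$. Then $K_i$ misses all live cores. It misses all existing guests and batches, since their homes exceed $i$. If $l$ was sealed in iteration $i'\ge i$, then $K_l\cap K_i\subseteq R_l^{i'}$, so $K_i$ also misses $M_l$.

Finally, R3 places exactly the unplaced points with home $i$. ∎

The next lemma is the main step. It holds even when $D$ is much larger than its host.

**Lemma 5.** *When R3 adds $D$ to $G_l$, the quantity $W(K_l\cup G_l)$ increases by at most $\frac\gamma2\alpha(D)$.*

*Proof.* Let $i$ be the current iteration and let $G$ be the guest set before the addition. Write $s=s_l$ and $z=z_l$, and pick $j\in K_i\cap K_l$. By Lemma 3, we have $s\le s_i$ and $\alpha_j\le\theta_i\le\alpha_u$ for all $u\in D$. For such $u$,

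$$\delta(u,z)\le\delta(u,z_i)+\delta(z_i,j)+\delta(j,z)\le(3+1+1)(\alpha_u/s)^{1/p}.$$

The same argument applied to each earlier guest when it was added. Therefore

$$s\,c(u,z)\le5^p\alpha_u\qquad\text{for all }u\in G\cup D.\tag{5}$$

If $l=i$, then $G=\emptyset$. Otherwise $l$ was not sealed in R1 of this iteration, so $\alpha(G)/2<\alpha(R_l^i)\le s\theta_i$. In both cases

$$\alpha(G)\le2s\theta_i.$$

Every point of $G$ has home greater than $i$, and hence dual value at least $\theta_i>0$. Thus $|G|\le2s$. By Lemma 3(a) and (5),

$$c(z,K_l\cup G)\le\alpha_j+5^p\alpha(G)/s\le(1+2\cdot5^p)\,\theta_i.$$

For $u\in D$, inequalities (1) and (5) now give

$$c(u,K_l\cup G)\le\tau\big(3s\,c(u,z)+c(z,K_l\cup G)\big)\le\tau(5^{p+1}+1)\,\alpha_u.$$

For pairs inside $D$ we use the center $z_i$. Since $|D|\le2s_i$, inequality (2) and Lemma 3(b) give

$$W(D)\le2\tau s_i\,c(z_i,D)\le2\tau\,3^p\alpha(D).\tag{6}$$

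The total increase is at most $\tau(5^{p+1}+1+2\cdot3^p)\,\alpha(D)=\frac\gamma2\alpha(D)$. ∎

*Proof of Theorem 2.* Only (4) remains to be proved.

Let $C$ be a batch formed in iteration $i$. By Lemma 3(b), $\alpha(C)\ge2s_i\theta_i\ge2\lambda$. The calculation (6) also applies to $C$ and gives $W(C)/\gamma\le\alpha(C)/2$. These two bounds imply (4).

Now let $C=M_l\cup G_l$. Any points released from $K_l$ have total dual value at most the reserve. Hence

$$\alpha(C)\ge\alpha(K_l)+\tfrac12\alpha(G_l)=\lambda+s_l\,c(z_l,K_l)+\tfrac12\alpha(G_l).$$

By (2) and Lemma 5,

$$W(C)\le W(K_l\cup G_l)\le\tau s_l\,c(z_l,K_l)+\tfrac\gamma2\alpha(G_l).$$

Since $\tau\le\gamma$, inequality (4) follows. ∎

## 4. Rounding two clusterings

**Theorem 6.** *Let $\mathcal P,\mathcal Q$ be partitions of $X$ with $|\mathcal P|\le k<|\mathcal Q|$, and put*

$$a=\frac{|\mathcal Q|-k}{|\mathcal Q|-|\mathcal P|}.$$

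*In deterministic polynomial time one can find a partition into at most $k$ clusters whose cost is at most*

$$4\tau^2a\operatorname{cost}(\mathcal P)+(1+22\tau^4a)\operatorname{cost}(\mathcal Q).$$

### 4.1 A random forest

Regard the clusters of $\mathcal P$ and $\mathcal Q$ as distinct *nodes*, even if two of them are equal as sets. Give $A\in\mathcal P$ rank $|A|$, and give $B\in\mathcal Q$ rank $4\tau|B|$. Order all nodes by nondecreasing rank, breaking ties arbitrarily.

Each point $x$ lies in two nodes. Call the later one its *owner* $o(x)$, and write $\mathcal Q(x)$ for the one in $\mathcal Q$. For a node $v$, put

$$O_v=\{x\in v:o(x)=v\},\qquad J_v=v\setminus O_v.$$

Independently, each node $v$ with $O_v\ne\emptyset$ picks a uniformly random *delegate* in $O_v$. Its *parent* $\pi(v)$ is the other node containing that delegate. Parents precede their children in the order. So the edges $\{v,\pi(v)\}$ form a forest, which is bipartite between $\mathcal P$ and $\mathcal Q$.

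For $Z\subseteq\mathcal Q$, let $N(Z)\subseteq\mathcal P$ be its set of neighbors in the forest. Define a clustering $\mathcal S(Z)$, with clusters labeled by $(\mathcal Q\setminus Z)\cup N(Z)$, as follows.

* If $\mathcal Q(x)\notin Z$, then $x$ *stays* in $\mathcal Q(x)$.
* If $\mathcal Q(x)\in Z$, then $x$ *moves*. It goes to $o(x)$ if $o(x)\in N(Z)$, and to $\pi(o(x))$ otherwise.

The last destination is always an available label. If $o(x)\in Z$, its parent lies in $N(Z)$. If $o(x)\in\mathcal P\setminus N(Z)$, its parent lies in $\mathcal Q\setminus Z$. Therefore

$$|\mathcal S(Z)|\le|\mathcal Q|-|Z|+|N(Z)|.\tag{7}$$

### 4.2 The cost of new pairs

Put $H_v=O_v$ for $v\in\mathcal P$, and $H_v=v$ for $v\in\mathcal Q$. At each node $v$, list the following pairs of points.

1. If $v\in\mathcal P$, all unordered pairs in $O_v$.
2. All unordered pairs whose owners are two distinct children of $v$.
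3. All ordered pairs $(x,x')$ with $\pi(o(x))=v$ and $x'\in H_v$.

Charge the cost $c(x,x')$ of each listed pair to $\mathcal Q(x)$. For unordered pairs, either endpoint may serve as $x$. Let $w_B$ be the total charge to $B\in\mathcal Q$, and let $T=w(\mathcal Q)$. These quantities depend on the forest but not on $Z$.

**Lemma 7.** *For every $Z\subseteq\mathcal Q$, we have $\operatorname{cost}(\mathcal S(Z))\le\operatorname{cost}(\mathcal Q)+w(Z)$.*

*Proof.* Pairs that are together in $\mathcal Q$ are paid for by $\operatorname{cost}(\mathcal Q)$. Suppose $x,x'$ receive the same label $v$ but $\mathcal Q(x)\ne\mathcal Q(x')$. Then at least one of them moved.

If only $x$ moved, then $v=\mathcal Q(x')=\pi(o(x))$. So $(x,x')$ has type 3 and is charged to $\mathcal Q(x)\in Z$.

If both moved, each has as owner either $v\in\mathcal P$ or a child of $v$. If the owners coincide, the common owner lies in $\mathcal P$, and the pair has type 1 at that node. Otherwise the pair has type 2 or, in a suitable order, type 3 at $v$. In all these cases it is charged to a node of $Z$, since both $\mathcal Q(x)$ and $\mathcal Q(x')$ lie in $Z$. ∎

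**Lemma 8.** $\mathbb E[T]\le2\tau^2\operatorname{cost}(\mathcal P)+11\tau^4\operatorname{cost}(\mathcal Q)$.

*Proof.* For $y\in X$, define $e_y=c(y,O_{o(y)})/|O_{o(y)}|$. We first show that every node $v$ satisfies

$$|v|\,e(O_v)\le2\tau W(v).\tag{8}$$

This is trivial if $O_v$ is empty. Otherwise, summing (2) for $C=O_v$ over $z\in J_v$ gives $|J_v|\,W(O_v)/|O_v|\le\tau\,c(J_v,O_v)$. Since $e(O_v)=2W(O_v)/|O_v|$, we obtain

$$|v|\,e(O_v)\le2W(O_v)+2\tau\,c(J_v,O_v)\le2\tau W(v).$$

A node is a child of $v$ exactly when its delegate lies in $J_v$. By independence, the expected cost of the type 2 pairs at $v$ is

$$\sum_{\substack{\{y,y'\}\subseteq J_v\\o(y)\ne o(y')}}\frac{c(O_{o(y)},O_{o(y')})}{|O_{o(y)}|\,|O_{o(y')}|}.$$

Applying (1) twice bounds each summand by $\tau^2(e_y+c(y,y')+e_{y'})$. So the sum is at most

$$\tau^2\big(|J_v|\,e(J_v)+W(J_v)\big).$$

Similarly, the expected cost of the type 3 pairs at $v$ is

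$$\sum_{y\in J_v}\frac{c(O_{o(y)},H_v)}{|O_{o(y)}|}\le\tau\big(|H_v|\,e(J_v)+c(J_v,H_v)\big).$$

For $A\in\mathcal P$ we have $|J_A|+|H_A|=|A|$ and $W(O_A)+W(J_A)+c(J_A,H_A)=W(A)$. For $B\in\mathcal Q$ we have $W(J_B)+c(J_B,H_B)\le3W(B)$. Adding all three types gives

$$\mathbb E[T]\le\tau^2\sum_{A\in\mathcal P}\big(|A|\,e(J_A)+W(A)\big)+\tau^2\sum_{B\in\mathcal Q}\big(2|B|\,e(J_B)+3W(B)\big).$$

A point of $J_A$ is owned by some $B\in\mathcal Q$ with $|A|\le4\tau|B|$. A point of $J_B$ is owned by some $A\in\mathcal P$ with $4\tau|B|\le|A|$. Regrouping by owner and using (8), we get

$$\sum_A|A|\,e(J_A)\le4\tau\sum_B|B|\,e(O_B)\le8\tau^2\operatorname{cost}(\mathcal Q),$$

$$\sum_B2|B|\,e(J_B)\le\frac1{2\tau}\sum_A|A|\,e(O_A)\le\operatorname{cost}(\mathcal P).$$

The lemma follows because $8\tau^2+3\le11\tau^2$. ∎

The total $T$ is a sum of polynomially many terms, each depending on at most two delegates. The method of conditional expectations therefore finds, in polynomial time, a forest with $T\le\mathbb E[T]$. Fix this forest.

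### 4.3 Choosing the clusters to close

**Lemma 9.** *Let $t=|\mathcal Q|-k$. In polynomial time one can find $Z\subseteq\mathcal Q$ with $|Z|-|N(Z)|\ge t$ and $w(Z)\le2aT$.*

*Proof.* We first prove existence. Let $\Delta=|\mathcal Q|-|\mathcal P|$, so that $1\le t\le\Delta$ and $a=t/\Delta$.

Choose an inclusion-minimal $Z^*\subseteq\mathcal Q$ with $|Z^*|-|N(Z^*)|\ge\Delta$. One exists because $\mathcal Q$ itself satisfies the inequality. Every $A\in N(Z^*)$ has at least two neighbors in $Z^*$, since otherwise we could delete its only neighbor from $Z^*$.

Consider the forest induced on $Z^*\cup N(Z^*)$. Forget the earlier orientation and root each tree at a node of $Z^*$. For the rest of this proof, "parent" and "child" refer to this rooting. Each $A\in N(Z^*)$ has a parent and $d_A\ge1$ children.

Place one token on each root and $d_A-1$ tokens on each $A$. The number of tokens is $|Z^*|-|N(Z^*)|\ge\Delta$. Select $t$ tokens uniformly at random, so that each is selected with the same probability $q\le a$. Let $n_A\le d_A-1$ be the number selected at $A$.

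Construct $Z$ from the top down.

* Put a root in $Z$ if its token is selected.
* Call $A$ *used* if its parent is in $Z$ or $n_A>0$. If $A$ is used, put a uniformly random set of $n_A+1$ of its children in $Z$.

Then $N(Z)$ is exactly the set of used nodes, and $|Z|=t+|N(Z)|$.

We claim that $\Pr[B\in Z]\le2q$ for every $B\in Z^*$. This holds for roots. If it holds for the parent of $A$, then $\Pr[A\text{ is used}]\le2q+(d_A-1)q$. So each child $B$ of $A$ satisfies

$$\Pr[B\in Z]=\frac{\mathbb E[n_A]+\Pr[A\text{ is used}]}{d_A}\le\frac{2(d_A-1)q+2q}{d_A}=2q.$$

Thus $\mathbb E[w(Z)]\le2aT$, which proves existence.

To find such a set, minimize $w(Z)$ over pairs $Z\subseteq\mathcal Q$, $Y\subseteq\mathcal P$ such that $|Z|-|Y|\ge t$ and no forest edge joins $Z$ to $\mathcal P\setminus Y$. Dynamic programming on the forest solves this exactly. For each rooted subtree, store the minimum weight for each value of $|Z|-|Y|\in[-n,n]$ and each choice of whether its root is selected. Combine the children of a node, and finally the trees, one at a time. ∎

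*Proof of Theorem 6.* Take $Z$ from Lemma 9. By (7), $\mathcal S(Z)$ has at most $k$ clusters. By Lemma 7, its cost is at most $\operatorname{cost}(\mathcal Q)+2aT$. Lemma 8 gives the stated bound. ∎

## 5. Proof of Theorem 1

If the points occupy at most $k$ distinct locations, return a clustering of cost zero. Otherwise, let $c_0$ be the smallest positive value of $c$, and let $Y$ consist of $k+1$ points at distinct locations. Every $C$ satisfies $\sigma(C)\ge c_0(|C\cap Y|-1)$. Summing against an optimal LP solution $x$ gives

$$L\ge c_0\big((k+1)-k\big)=c_0.$$

Put $\varepsilon=c_0/(24n)$, so that $\varepsilon n\le L/24$.

For every $\lambda>0$, Theorem 2 gives

$$\lambda|\mathcal S_\lambda|+\frac{\operatorname{cost}(\mathcal S_\lambda)}\gamma\le\alpha(X)\le\sum_Cx_C\,\alpha(C)\le\lambda k+L.\tag{9}$$

**Finding two clusterings.** If $|\mathcal S_\varepsilon|\le k$, return $\mathcal S_\varepsilon$. By (9), its cost is at most $\frac{25}{24}\gamma L$.

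Otherwise put $\Lambda=2W(X)+1$. Since $\Lambda>L$, inequality (9) forces $|\mathcal S_\Lambda|\le k$. Bisect $[\varepsilon,\Lambda]$, keeping more than $k$ clusters at the left endpoint and at most $k$ at the right endpoint. This does not require $|\mathcal S_\lambda|$ to be monotone in $\lambda$.

After polynomially many steps we have $\lambda_1<\lambda_2\le\lambda_1+\varepsilon$ such that $\mathcal Q=\mathcal S_{\lambda_1}$ and $\mathcal P=\mathcal S_{\lambda_2}$ satisfy $|\mathcal P|\le k<|\mathcal Q|$. With $a$ as in Theorem 6,

$$a(k-|\mathcal P|)=(1-a)(|\mathcal Q|-k)\le n.$$

Combining the two instances of (9) with weights $a$ and $1-a$ yields

$$V:=a\operatorname{cost}(\mathcal P)+(1-a)\operatorname{cost}(\mathcal Q)\le\gamma(L+\varepsilon n)\le\tfrac{25}{24}\gamma L.$$

**Rounding.** If $a\ge1/(6\tau^2)$, return $\mathcal P$. Its cost is at most $6\tau^2V$.

Otherwise return the partition from Theorem 6. In this case $a<1/6$, and

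$$1+22\tau^4a\le1+\tfrac{11}3\tau^2\le5\tau^2\le6\tau^2(1-a).$$

So the cost is again at most $6\tau^2V$.

In every case the output has at most $k$ clusters and costs at most

$$\tfrac{25}{24}\cdot6\tau^2\gamma L=\tfrac{25}{16}\,8^p\,(5^{p+1}+2\cdot3^p+1)\,L\le10\cdot40^p\,L.$$

The last step uses $5^{p+1}+2\cdot3^p+1\le\frac{32}5\,5^p$ for $p\ge1$. ∎

If exactly $k$ nonempty clusters are required, split clusters arbitrarily. This does not increase the cost.
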